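\documentclass[12pt]{iopart}
\usepackage{iopams}
\eqnobysec
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\qed}{\begin{flushright}$\square$\end{flushright}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\begin{document}

\title{Spin-wave domination for non-abelian sigma models on an arbitrary graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the spin-wave formula is an upper bound for the correlations of lattice sigma models with a compact connected symmetry group. The bound holds on every finite graph and at every temperature. Its exponent is one half of the Casimir eigenvalue times an effective resistance. For the $O(N)$ model at low temperature, this multiplies the McBryan--Spencer exponent by $N-1$. The conductances are explicit, and the exponent is asymptotically optimal on each graph. Principal chiral and $CP^{n-1}$ models are included. For the heat kernel action, the law of a spin is shown to factor exactly into a Brownian motion and a positive remainder.
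\end{abstract}

\section{Introduction}

A lattice sigma model is a system of classical spins on a graph, with an energy invariant under a compact Lie group. Its spin-wave approximation replaces the fluctuations of the spins by a Gaussian free field. Consider an observable in a representation with Casimir eigenvalue $\lambda$. In this approximation, its normalized two-point function is $\exp(-\lambda R/2)$, where $R$ is the effective resistance between the two points when the couplings are read as conductances. We shall speak of spin-wave domination when an expression of this form bounds the true correlation from above, on all graphs and at all temperatures.

For the circle this is classical. In the Villain model \cite{Vil}, the spin waves decouple from the vortices \cite{JKKN}, and the vortices can only decrease the correlation; see \cite{GS} for a quantitative version. For the cosine interaction, the corresponding estimate is due to McBryan and Spencer \cite{MS}. Their argument carries over to general graphs \cite{BK}.

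For non-abelian groups, the spin waves interact and this decoupling is lost. The complex rotations of \cite{MS} still apply, but they involve one generator only. In the $O(N)$ model they give the coefficient $1$, whereas $\lambda=N-1$. The method of real rotations \cite{DS,ISV} and the extension of \cite{MS} in \cite{GV} cover very general interactions, but do not yield the spin-wave constant. Much is known on particular lattices. On $\mathbb{Z}^d$, $d\geq3$, there are low-temperature expansions \cite{BO,GO}. On $\mathbb{Z}^2$, the exponential decay predicted by Polyakov \cite{Pol} for $N\geq3$ has recently been proved \cite{OAI,DHY,Li}. These results leave open whether spin-wave domination holds in the non-abelian case. We have not seen this question recorded as a formal conjecture, and we know of no earlier answer to it.

We show that it does hold. For the $O(N)$ model with couplings $\beta_e>0$ on any finite connected graph, the result reads
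\be\label{intro}
|\langle\phi_x\cdot\phi_y\rangle|\leq\exp\left(-\frac{N-1}{2}\,R(x,y)\right),
\ee
where $R(x,y)$ is computed with the conductances $\beta_e+(N+4)/6$. On each graph, the two sides of \eref{intro} agree to first order in the temperature.

The proof uses the electrical potential as a time coordinate. The spins on an equipotential then form a single mechanical system. The observable gives this system a squared angular momentum $\lambda$, and the resulting centrifugal barrier produces the decay. We rely on three known tools: the extension of a lattice field to the edges by Brownian bridges, as in the work of Lupu \cite{Lupu}; the domination of semigroups through Kato's inequality \cite{Kato,HSU}; and the logarithmic Sobolev inequality of Gross \cite{Gross}.

The paper is arranged in the following way. The models and the main theorem are presented in section 2. In section 3, the Gibbs expectation is written as a product of transfer operators between equipotentials. In section 4, we prove the bound, show that it is optimal and work out the standard examples. Section 5 treats the heat kernel action, for which a stronger, exact factorization holds. Its proof is in the appendix.

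\section{The family of models}

Let $G$ be a compact connected Lie group. Fix an invariant inner product on its Lie algebra and an orthonormal basis $(X_a)$. Let $G$ act orthogonally on $\R^N$, whose Euclidean norm is written $|\cdot|$. We choose a $G$-invariant seminorm $\|\cdot\|$ on $\R^N$ such that
\be\label{semi}
|X\phi|\leq|X|\,\|\phi\|
\ee
for every $\phi$ and every $X$ in the Lie algebra. We put
\be
L=\max_{|\phi|=1}\|\phi\|,\qquad\gamma=\E\|\xi\|^2,
\ee
where $\xi$ is a standard Gaussian vector in $\R^N$.

Let $(V,E)$ be a finite connected graph with couplings $\beta_e>0$. On a non-empty set $B\subset V$, the spins are fixed to arbitrary values with $\|\phi_v\|\leq1$. Every other vertex carries a $G$-invariant probability measure $\rho_v$ with compact support in $\{\|\phi\|\leq1\}$. The Gibbs measure, with expectation $\langle\cdot\rangle$, is proportional to
\be\label{gibbs}
\exp\Bigg(-\frac12\sum_{e=\{v,w\}}\beta_e|\phi_v-\phi_w|^2\Bigg)\prod_{v\notin B}\rho_v(d\phi_v).
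\ee
For spins of fixed length, the weight is a constant multiple of $\exp(\sum\beta_e\,\phi_v\cdot\phi_w)$.

Let $D$ be an orthogonal representation of $G$ on a Euclidean space $\mathcal{V}$, with
\be\label{cas}
\sum_aD(X_a)^2=-\lambda.
\ee
Unitary representations are regarded as real ones. Our observables are the continuous maps $Y:\R^N\to\mathcal{V}$ that are equivariant, $Y(g\phi)=D(g)Y(\phi)$.

Finally, set
\be\label{b1}
b_e=\left(\sqrt{\beta_e}+\sqrt{\gamma/6}\right)^2.
\ee
If $\|\cdot\|$ is the Euclidean norm, we use instead the smaller value
\be\label{b2}
b_e=\beta_e+N/6.
\ee

\begin{theorem}\label{main}
Let the numbers $c_e>0$ satisfy
\be\label{cond}
c_e\geq b_e+\frac{\lambda L^2}{\pi^2c_e}.
\ee
Let $x\notin B$, and let $R$ be the effective resistance between $x$ and $B$ for the conductances $c_e$. Then
\be\label{bound}
|\langle Y(\phi_x)\rangle|\leq|Y|_\infty\,e^{-\lambda R/2},
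\ee
where $|Y|_\infty$ is the maximum of $|Y|$ on the support of $\rho_x$.
\end{theorem}

For free boundary conditions and $\rho_x=\rho_y$, we may condition on $\phi_y$ and take $B=\{y\}$. This gives
\be\label{two}
|\langle Y(\phi_x)\cdot Y(\phi_y)\rangle|\leq|Y|_\infty^2\,e^{-\lambda R(x,y)/2}.
\ee

\section{Decomposition along equipotentials}

Let $u$ be the potential of a unit current flowing from $x$ to $B$ through the conductances $c_e$, with $u=0$ on $B$. For $e=\{v,w\}$, write $\delta_e=|u(v)-u(w)|$. Then \cite{LP}
\be\label{pot}
0\leq u\leq u(x)=R,\qquad\sum_ec_e\delta_e^2=R.
\ee
Let $0=s_0<s_1<\dots<s_k=R$ be the values of $u$, and let $h_j=s_j-s_{j-1}$. The edges joining $\{u\geq s_j\}$ to $\{u\leq s_{j-1}\}$ separate $x$ from $B$, and the current crosses all of them in the same direction. Their currents $c_e\delta_e$ therefore add up to one. In particular,
\be\label{grad}
\delta_e\leq1/c_e\qquad\mbox{for every }e.
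\ee

Up to a constant, the weight of the edge $e$ in \eref{gibbs} is the transition density of Brownian motion in $\R^N$ over the time $T_e=1/\beta_e$. We attach to $e$ a Brownian bridge $W_e(\tau)$, $0\leq\tau\leq T_e$, between the spins at its ends. Given the spins, these bridges are independent. We keep the notation $\langle\cdot\rangle$ for the enlarged expectation.

Extend $u$ linearly along each edge. If $\delta_e>0$, an increment $ds$ of the potential corresponds to the time
\be\label{mass}
d\tau=ds/m_e,\qquad m_e=\beta_e\delta_e.
\ee
We denote by $\phi_e(s)$ the value of $W_e$ at the point of potential $s$.

Now insert a vertex wherever an edge passes through one of the levels $s_j$, and give it the Lebesgue measure as its $\rho_v$. This measure is $G$-invariant. By the Markov property, the insertion does not change the law of the spins and bridges. Let $V_j$ be the set of old and new vertices at level $s_j$, so that $B\subset V_0$ and $x\in V_k$. Each edge now either lies within a level or joins two consecutive levels. Let $w_j$ be the product of the weights of the edges within $V_j$. Let $E_j$ be the set of edges between $V_{j-1}$ and $V_j$, with ends $e^-\in V_{j-1}$ and $e^+\in V_j$. The product of the weights of the edges in $E_j$ is the kernel of
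\be
P_j=\exp\Bigg(\frac{h_j}{2}\sum_{e\in E_j}\frac{\Delta_e}{m_e}\Bigg)
\ee
on $(\R^N)^{E_j}$. Here $\Delta_e$ is the Laplacian in the variable $e$, and each piece of an edge keeps the mass $m_e$ of that edge.

We integrate out the levels from the top. Start with the function $f_k(\phi)=Y(\phi_x)$ of the spins in $V_k$. Given $f_j$, let $\mu_j$ be the image of the $\mathcal{V}$-valued measure $f_jw_j\prod_{v\in V_j}\rho_v$ under the map $\phi\mapsto(\phi_{e^+})_{e\in E_j}$, and put
\be\label{rec}
f_{j-1}(\phi)=(P_j\mu_j)\big((\phi_{e^-})_{e\in E_j}\big).
\ee
Each $\mu_j$ is finite, since every inserted spin is integrated against a Gaussian density. By Fubini's theorem,
\be\label{last}
Z\langle Y(\phi_x)\rangle=\int f_0\,w_0\prod_{v\in V_0\setminus B}\rho_v(d\phi_v),
\ee
where $Z$ is the same expression with $Y$ replaced by $1$. The boundary spins enter only in \eref{last}. All the earlier weights and measures are $G$-invariant, so each $\mu_j$ is equivariant under the simultaneous rotation of its variables.

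\section{Spin-wave domination}

We prove Theorem \ref{main} in three steps. Equivariance first produces a repulsive potential in each layer, which depends on a moment of inertia. We then estimate the contribution of one edge to this moment. The two estimates are combined last.

\subsection{The centrifugal barrier in one layer}

Fix a layer and drop the index $j$. Give $(\R^N)^{E_j}$ the metric $\sum m_e|d\phi_e|^2$, and let $\nabla$ and $\Delta$ be its gradient and Laplacian. Define
\be
I(\phi)=\sum_em_e\|\phi_e\|^2,\qquad U=\frac\lambda2\,(2-I)_+.
\ee
Thus $0\leq U\leq\lambda$. Write $P(s)=e^{s\Delta/2}$ and $P^U(s)=e^{s(\Delta/2-U)}$. We claim that every finite equivariant measure $\mu$ satisfies
\be\label{kato}
|P(h)\mu|\leq P^U(h)|\mu|
\ee
pointwise, where $|\mu|$ is the total variation measure of $\mu$.

Let $F$ be a smooth equivariant function, and consider a point $\phi$ with $F\neq0$. By \eref{semi}, the map $J:X\mapsto(X\phi_e)_e$ from the Lie algebra to the tangent space has norm at most $\sqrt I$. Equivariance gives $dF(JX)=D(X)F$, and this vector is orthogonal to $F$. Let $\Pi$ be the orthogonal projection of $\mathcal{V}$ onto $F^\perp$. By \eref{cas}, in Hilbert--Schmidt norms,
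\be
\lambda|F|^2=\sum_a|D(X_a)F|^2=|\Pi\,dF\,J|^2\leq I\,|\Pi\,dF|^2.
\ee
We have $|\Pi\,dF|^2=|\nabla F|^2-\big|\nabla|F|\big|^2$ and $I(2-I)_+\leq1$. Hence
\be\label{barrier}
|\nabla F|^2-\big|\nabla|F|\big|^2\geq2U|F|^2.
\ee

Now take $F=P(s)\mu$, which is equivariant and solves the heat equation. For $\varepsilon>0$, let $n=(|F|^2+\varepsilon^2)^{1/2}$. Then
\be\label{sub}
\fl\left(\partial_s-\frac\Delta2\right)n=-\frac12\left(\frac{|\nabla F|^2}{n}-\frac{|F\cdot\nabla F|^2}{n^3}\right)\leq-\frac{U|F|^2}{n}\leq-Un+\lambda\varepsilon.
\ee
The first inequality follows from \eref{barrier} where $F\neq0$, and is evident where $F=0$. The second uses $|F|^2/n\geq n-\varepsilon$.

Let $0<\eta<h$. For $\eta\leq s\leq h$, the function $n$ and its derivatives are bounded. It\^o's formula and \eref{sub} then give
\be
n(h)\leq P^U(h-\eta)\,n(\eta)+\lambda\varepsilon h.
\ee
Let $\varepsilon\to0$. Since $|P(\eta)\mu|\leq P(\eta)|\mu|\leq e^{\lambda\eta}P^U(\eta)|\mu|$, we find $|P(h)\mu|\leq e^{\lambda\eta}P^U(h)|\mu|$. The limit $\eta\to0$ is \eref{kato}.

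\subsection{The moment of inertia of one edge}

Fix an edge of the original graph and the spins at its ends, and drop the index $e$. Put
\be
\Theta^2=\int_0^T\|W(\tau)\|^2d\tau,\qquad\zeta=\frac{LT}{\pi}.
\ee
We shall show that
\be\label{moment}
\E\,e^{\kappa\Theta^2/2}\leq\exp\left(\frac{\kappa T^2b}{2(1-\kappa\zeta^2)}\right),\qquad\kappa\geq0,\quad\kappa\zeta^2<1.
\ee

The bridge has the expansion
\be\label{sine}
W(\tau)=\ell(\tau)+\sum_{p\geq1}\xi_p\,\frac{\sqrt{2T}}{\pi p}\sin\frac{\pi p\tau}{T},
\ee
where $\ell$ interpolates linearly between the two spins and the $\xi_p$ are independent standard Gaussian vectors. By convexity, $\|\ell(\tau)\|\leq1$. Each component of $W-\ell$ has variance $\tau(T-\tau)/T$, whose integral is $T^2/6$. Minkowski's inequality gives $(\E\,\Theta^2)^{1/2}\leq\sqrt T+T\sqrt{\gamma/6}$. For the Euclidean norm, the cross term has mean zero and $\E\,\Theta^2\leq T+NT^2/6$. In both cases, by \eref{b1} and \eref{b2},
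\be\label{mean}
\E\,\Theta^2\leq T^2b.
\ee

The passage from \eref{mean} to \eref{moment} is the known Herbst argument for the square of a Lipschitz function \cite{AMS,BG}, which we recall. Truncate the series \eref{sine}. By Parseval's identity, $\Theta$ is then a $\zeta$-Lipschitz function of finitely many standard Gaussian variables. Hence $\psi(\kappa)=\log\E\,e^{\kappa\Theta^2/2}$ is finite for $\kappa\zeta^2<1$. Gross's inequality \cite{Gross} states that
\be
\E f^2\log f^2-\E f^2\,\log\E f^2\leq2\,\E|\nabla f|^2.
\ee
With $f=e^{\kappa\Theta^2/4}$, it gives $\kappa\psi'-\psi\leq\kappa^2\zeta^2\psi'$. This says that $(\kappa^{-1}-\zeta^2)\psi(\kappa)$ is non-increasing. Its limit at $\kappa=0$ is $\E\,\Theta^2/2$, and so
\be
\psi(\kappa)\leq\frac{\kappa\,\E\,\Theta^2}{2(1-\kappa\zeta^2)}.
\ee
The truncated variables converge to $\Theta$ in $L^2$. Fatou's lemma removes the truncation, and \eref{mean} then gives \eref{moment}.

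\subsection{The bound on the whole graph}

Repeat the recursion \eref{rec} with $Y$ replaced by the constant $|Y|_\infty$, and with $P^U(h_j)$ in place of $P_j$. By \eref{kato} and downward induction on $j$, the resulting scalar functions dominate the $|f_j|$. By the Feynman--Kac formula, the kernel of $P^U(h_j)$ is that of $P_j$ multiplied by the expectation of $\exp(-\int U\,ds)$ over the bridges of the layer. Therefore \eref{last} gives
\be\label{fk}
|\langle Y(\phi_x)\rangle|\leq|Y|_\infty\left\langle\exp\left(-\frac\lambda2\int_0^R(2-I(s))_+\,ds\right)\right\rangle,
\ee
where $I(s)=\sum m_e\|\phi_e(s)\|^2$, the sum being over the edges that cross the level $s$.

By \eref{mass}, $\int_0^RI(s)\,ds=\sum_em_e^2\Theta_e^2$, with the sum over the original edges. Since $(2-I)_+\geq2-I$, we obtain
\be\label{prod}
|\langle Y(\phi_x)\rangle|\leq|Y|_\infty\,e^{-\lambda R}\Big\langle\prod_ee^{\lambda m_e^2\Theta_e^2/2}\Big\rangle.
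\ee
Condition on the spins at the original vertices, so that the factors become independent. We apply \eref{moment} with $\kappa=\lambda m_e^2$. Then $\kappa T_e^2=\lambda\delta_e^2$ and, by \eref{grad} and \eref{cond},
\be
1-\kappa\zeta_e^2=1-\frac{\lambda L^2\delta_e^2}{\pi^2}\geq1-\frac{\lambda L^2}{\pi^2c_e^2}\geq\frac{b_e}{c_e}>0.
\ee
The edge $e$ thus contributes at most $\exp(\lambda c_e\delta_e^2/2)$. By \eref{pot}, the product of these numbers is $e^{\lambda R/2}$. Inserting this in \eref{prod} proves Theorem \ref{main}.

\subsection{Optimality}

Suppose that each $\rho_v$ is the invariant measure on one orbit $G\phi_*$, with $\|\phi_*\|=1$. Let $\mathfrak{m}$ be the orthogonal complement of the Lie algebra of the stabilizer of $\phi_*$, and suppose that
\be\label{normal}
|X\phi_*|=|X|,\qquad X\in\mathfrak{m}.
\ee
This holds in all the examples below. Fix the graph, set the boundary spins equal to $\phi_*$, and take the couplings $\beta_e/\varepsilon$. Let $R_0$ be the resistance between $x$ and $B$ for the conductances $\beta_e$.

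The energy has a unique minimum, at the constant configuration, and this minimum is non-degenerate. Near it, write $\phi_v=\exp(\sqrt\varepsilon\,\theta_v)\phi_*$ with $\theta_v\in\mathfrak{m}$. By \eref{normal}, the energy tends to $\frac12\sum\beta_e|\theta_v-\theta_w|^2$ as $\varepsilon\to0$. Under the corresponding Gaussian measure, $\theta_x$ has covariance $R_0$ times the identity.

The function $Y(\phi)\cdot Y(\phi_*)$ on the orbit is maximal at $\phi_*$. The trace of its Hessian there is $-\lambda|Y|_\infty^2$, by \eref{cas} and because the stabilizer fixes $Y(\phi_*)$. Laplace's method gives
\be\label{laplace}
\langle Y(\phi_x)\rangle\cdot Y(\phi_*)=|Y|_\infty^2\left(1-\frac{\varepsilon\lambda R_0}{2}+o(\varepsilon)\right).
\ee
The smallest solution of \eref{cond} satisfies $\varepsilon c_e\to\beta_e$, so that $R=\varepsilon R_0+o(\varepsilon)$. For $\lambda>0$ and $Y(\phi_*)\neq0$, there is therefore no graph on which the exponent in \eref{bound} can be multiplied by a constant larger than one.

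Some difference between $c_e$ and $\beta_e$ is necessary. On a single edge, the $O(N)$ correlation is $\beta/N+O(\beta^3)$, which exceeds $e^{-(N-1)/(2\beta)}$ for small $\beta$.

\subsection{Case of the $O(N)$ model}

Take $G=SO(N)$, $N\geq2$, with $|X|^2=\frac12\mathrm{tr}\,X^TX$, and let the spins be uniform on the unit sphere. The Euclidean norm satisfies \eref{semi}, and $L=1$. Spherical harmonics of degree $l$ have $\lambda=l(l+N-2)$.

For $Y(\phi)=\phi$, we have $\lambda=N-1$. If $c_e\geq N/6$, then $\lambda/(\pi^2c_e)<6/\pi^2<2/3$. Hence \eref{cond} holds with
\be
c_e=\beta_e+\frac{N+4}{6},
\ee
and \eref{two} becomes \eref{intro}.

Let us record three consequences for a constant coupling $\beta$, with $c=\beta+(N+4)/6$. In $\mathbb{Z}^2$ with unit conductances, the resistance from the centre of a box of radius $r$ to its boundary is $(2\pi)^{-1}\log r+O(1)$ \cite{LL}. Condition on the spins outside two non-adjacent boxes centred at $x$ and $y$, and apply Theorem \ref{main} in each box. Every Gibbs state then satisfies
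\be\label{plane}
|\langle\phi_x\cdot\phi_y\rangle|\leq\left(\frac{C}{|x-y|}\right)^{(N-1)/(2\pi c)},
\ee
with an absolute constant $C$. The exponent of \cite{MS} is $1/(2\pi\beta)$, up to an arbitrarily small loss. That exponent tends to zero when $N\to\infty$ with $\beta/N$ fixed, while the one in \eref{plane} has a positive limit.

In $\mathbb{Z}^d$, $d\geq3$, let $G_d$ be the resistance from a point to infinity for unit conductances. Every Gibbs state satisfies
\be
|\langle\phi_x\rangle|\leq\exp\left(-\frac{(N-1)G_d}{2c}\right).
\ee

Finally, consider the product of a path with a connected graph of $w$ vertices, with free boundary conditions. Two points $r$ steps apart along the path are separated by $r$ disjoint cuts of $w$ edges each. Thus $R\geq r/(cw)$, and the correlation is at most $\exp(-(N-1)r/(2cw))$.

\subsection{Case of matrix spins}

For the principal chiral model, let $G=SU(n)$, $n\geq2$, act by left multiplication on the complex $n\times n$ matrices. We use the inner product $\mathrm{Re}\,\mathrm{tr}\,\phi^*\phi'$ on the matrices and on the Lie algebra. The spins are uniform on $SU(n)$, and $\|\cdot\|$ is the operator norm, so that $L=1$. For $Y(\phi)=\phi$, we have $\lambda=n-1/n$.

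The operator norm of a real standard Gaussian matrix has mean at most $2\sqrt n$ \cite{DSz}, and variance at most $1$ because it is $1$-Lipschitz. Separating real and imaginary parts gives $\gamma\leq4(4n+1)\leq18n$. Hence \eref{cond} holds with $c_e=(\sqrt{\beta_e}+2\sqrt n)^2$, and
\be
\frac1n\,|\langle\mathrm{Re}\,\mathrm{tr}\,\phi_x^*\phi_y\rangle|\leq\exp\left(-\frac{n^2-1}{2n}\,R(x,y)\right).
\ee

For the $CP^{n-1}$ model, let $SU(n)$ act by conjugation on the Hermitian matrices, and let the spins be the orthogonal projections of rank one. We take for $\|\phi\|$ the difference between the largest and the smallest eigenvalue. Then $L^2=2$. A standard Gaussian Hermitian matrix is the Hermitian part of a standard complex one, so $\gamma\leq72n$. The traceless part of $\phi$ has $\lambda=2n$. With $c_e=(\sqrt{\beta_e}+4\sqrt n)^2$, we get
\be
\left|\langle\mathrm{tr}\,\phi_x\phi_y\rangle-\frac1n\right|\leq\left(1-\frac1n\right)e^{-nR(x,y)}.
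\ee

\section{A second family of models with heat kernel action}

Let $M=G/H$, with $H$ a closed subgroup, and let $d\sigma$ be its invariant probability measure. The $X_a$ act on $M$ as vector fields, and $\Delta=\sum_aX_a^2$ is the Laplacian of the normal metric. Let $p_t$ be the kernel of $e^{t\Delta/2}$. The non-abelian Villain model has a Gibbs measure proportional to
\be\label{villain}
\prod_{e=\{v,w\}}p_{t_e}(\sigma_v,\sigma_w)\prod_{v\notin B}d\sigma_v,
\ee
where $t_e>0$ and the spins on $B$ are fixed arbitrarily. For spheres, an infrared bound for this model was recently obtained in \cite{Han}.

In this family the conductances need no correction, and the domination extends to the whole law of a spin.

\begin{theorem}\label{factor}
Let $R$ be the effective resistance between $x\notin B$ and $B$ for the conductances $1/t_e$. There is a probability measure $\nu$ on $M$ such that the density of $\sigma_x$ under \eref{villain} is
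\be
\int_Mp_R(\sigma,\sigma')\,\nu(d\sigma').
\ee
\end{theorem}

In other words, $\sigma_x$ is distributed as a Brownian motion run for the time $R$ from a random starting point. On the circle, $\nu$ is the contribution of the vortices and of the boundary values. If $\Delta f=-\lambda f$, then
\be
|\langle f(\sigma_x)\rangle|\leq e^{-\lambda R/2}\max|f|.
\ee
Equality holds on a tree when $B$ is a single vertex whose spin maximizes $|f|$.

The theorem already has content for a star with centre $x$. It then says that a product of heat kernels $\prod_ep_{t_e}(\sigma_e,\cdot)$ on $M$ is a positive superposition of heat kernels at the time $(\sum_e1/t_e)^{-1}$. This extends the rule for multiplying Gaussian densities.

\section{Conclusion}

We have established spin-wave domination for sigma models with any compact connected symmetry group, on all finite graphs. For the standard actions, the conductances must be shifted by an explicit amount, and the exponent remains exact to leading order at low temperature. For the heat kernel action, the spin wave splits off as an exact Brownian factor.

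These are upper bounds, and they do not detect the further loss of order caused by the interaction of the spin waves. On $\mathbb{Z}^2$, at distances beyond the correlation length, the results of \cite{OAI,DHY,Li} are stronger than \eref{plane}. Our proof bounds the inertia tensor of an equipotential by the scalar $I$. It would be worthwhile to find out whether the full tensor leads to a comparable inequality with a running coupling.

\appendix
\section{Proof of the factorization}
\setcounter{section}{1}

We prove Theorem \ref{factor}. Apply the construction of section 3 with $c_e=1/t_e$. By the semigroup property of $p_t$, we may subdivide the edges at the levels $s_j$ without changing the law of $\sigma_x$ or the resistance $R$. An edge $e\in E_j$ carrying the current $i_e>0$ then has
\be
t_e=h_j/i_e,\qquad\sum_{e\in E_j}i_e=1.
\ee

On a product of copies of $M$, let $X_a^e$ act on the factor $e$, and put $\bar X_a=\sum_eX_a^e$ and $\Omega=\sum_a\bar X_a^2$. Let $S_t$ be the average of the simultaneous rotation by $g$ against the heat kernel of $G$ at time $t$. It acts on functions and on measures, and it preserves positivity and total mass. We have $S_tS_{t'}=S_{t+t'}$. On finite-dimensional invariant spaces, $S_t=e^{t\Omega/2}$. On a single copy of $M$, it has the kernel $p_t$.

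The proof rests on two lemmas.

\begin{lemma}\label{l1}
Let $P_j=\exp(\frac12\sum_{e\in E_j}t_e\Delta_e)$ and $0\leq\vartheta<1$. Then $P_j=S_{\vartheta h_j}Q_j$, where $Q_j$ has a smooth non-negative kernel and commutes with simultaneous rotations.
\end{lemma}
{\bf Proof:} Put $A=\sum_e\Delta_e/i_e-\vartheta\Omega$. Since the currents add up to one,
\be
A=(1-\vartheta)\sum_e\frac{\Delta_e}{i_e}+\vartheta\sum_a\sum_ei_e\left(\frac{X_a^e}{i_e}-\bar X_a\right)^2.
\ee
Thus $A$ is an elliptic sum of squares of divergence-free vector fields on a compact manifold. The operator $Q_j=e^{h_jA/2}$ therefore has a smooth non-negative kernel. It commutes with simultaneous rotations because the Casimir operators $\Delta_e$ and $\Omega$ do.

The joint eigenspaces of the $\Delta_e$ are finite-dimensional and invariant under rotations. On each of them, $\sum_e\Delta_e/i_e$ is a scalar, so $P_j=S_{\vartheta h_j}Q_j$ there. Their span is dense, and the identity follows.
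\qed

Next we describe the passage through a level. For a continuous function $F$ on $M^{E_j}$, consider the measure
\be\label{level}
F\big((\sigma_{e^+})_{e\in E_j}\big)\,w_j(\sigma)\prod_{v\in V_j}d\sigma_v,
\ee
where $w_j$ is the product of the heat kernels of the edges within $V_j$. If $1\leq j<k$, let $K_jF$ be its image under $\sigma\mapsto(\sigma_{e^-})_{e\in E_{j+1}}$. Let $K_kF$ be its image under $\sigma\mapsto\sigma_x$.

\begin{lemma}\label{l2}
Each $K_j$ preserves positivity, and $K_jS_t=S_tK_j$.
\end{lemma}
{\bf Proof:} Positivity is clear from \eref{level}. The weight $w_j$ and the product measure are $G$-invariant, and the coordinate maps are equivariant. Hence $K_j$ commutes with every simultaneous rotation. It is bounded from continuous functions to measures, so we may average over the rotation.
\qed

\noindent{\bf Proof of Theorem \ref{factor}:} Let $\mu$ be the image of $w_0\prod_{v\in V_0\setminus B}d\sigma_v$ under $\sigma\mapsto(\sigma_{e^-})_{e\in E_1}$, with the boundary spins at their given values. This is a positive measure. If $Z$ is the total mass of \eref{villain}, the law of $\sigma_x$ is
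\be
Z^{-1}K_kP_k\cdots K_1P_1\mu.
\ee
Insert the factorization of Lemma \ref{l1}. By the two lemmas, all the factors $S_{\vartheta h_j}$ can be moved to the left. Since $\sum_jh_j=R$, the law of $\sigma_x$ equals
\be
S_{\vartheta R}\,\nu_\vartheta,\qquad\nu_\vartheta=Z^{-1}K_kQ_k\cdots K_1Q_1\mu.
\ee
The measure $\nu_\vartheta$ is positive. It has mass one because $S_{\vartheta R}$ preserves mass.

Since $M$ is compact, $\nu_\vartheta$ converges weakly to a probability measure $\nu$ along some sequence $\vartheta\to1$. The kernels $p_{\vartheta R}$ converge uniformly to $p_R$. Hence the law of $\sigma_x$ is $S_R\nu$.
\qed

\end{document}
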